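\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}

\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cT{\mathcal{T}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\GG{\mathbb{G}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\rH{\mathrm{H}}
\newcommand\sH{\mathsf{H}}
\newcommand\sT{\mathsf{T}}
\newcommand\sB{\mathsf{B}}
\newcommand\sQ{\mathsf{Q}}
\newcommand{\epsi}{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
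\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\title{The non-smoothable K-semistable Gorenstein Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify K-semistable Gorenstein Fano threefolds up to deformation: each of them is smoothable or deforms to one of sixteen explicit families, and all sixteen occur. It follows that exactly 95 irreducible components of the K-moduli stack of Fano threefolds contain a Gorenstein variety.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the deformations of Fano threefolds with Gorenstein canonical singularities. The smooth ones form the 105 families of Iskovskikh, Mori and Mukai, and those with terminal singularities are smoothable by a theorem of Namikawa \cite{namikawa}. Prokhorov \cite[Conjecture~1.9]{prokhorov_degree} expected the same for compound Du Val (cDV) singularities. Petracci \cite{petracci} disproved this by exhibiting a curve of $A_n$-singularities which survives in every deformation.

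So there are deformation families beyond the classical ones. We determine all those which appear in the K-moduli stack. No assumption is made on the Picard rank or on the type of the singularities. The constructions named in Table~\ref{table} are explained in Setups~\ref{set:scrolls} and~\ref{set:blowups}.

\begin{theorem} \label{thm:main}
Let $\cM$ be the moduli stack of Fano threefolds with Gorenstein canonical singularities. Exactly sixteen irreducible components of $\cM$ contain a K-semistable threefold and no smooth threefold. They are the closures of the families in Table~\ref{table}.

In particular, a K-semistable Gorenstein Fano threefold is smoothable or deforms to a general member of one of these families.
\end{theorem}

\begin{table}[ht]
\begin{tabular}{cclc}
No. & $(-K)^3$ & Construction & Singularities \\
\hline
1 & 6 & $\sH(3,0,0)$, i.e.\ $X_{10} \subset \PP(1,1,3,3,5)$ & one $A_2$-line \\
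2 & 8 & $\sH(3,1,0)$ & one cone over $\FF_1$ \\
3 & 10 & $\sH(2,2,1)$ & one $A_1$-line \\
4 & 10 & $\sH(3,1,1)$ & three $A_1$-lines \\
5 & 10 & $X_5 \subset \PP(1,1,1,2,2)$ & one $A_1$-line \\
6 & 10 & $\sT(2,2,0,0)$ & one $A_1$-line \\
7 & 14 & $\sT(3,2,1,0)$ & one cone over $\FF_1$ \\
8 & 16 & $\sT(2,2,2,1)$ & one $A_1$-line \\
9 & 16 & $\sT(3,2,1,1)$ & two $A_1$-lines \\
10 & 16 & $\sB(\PP^1 \times \PP^2, \PP^1 \times \text{conic}, \PP^1 \times \text{point})$ & one $A_1$-line \\
11 & 16 & $\sQ(\FF_1,0,0)$ & two cones over $\FF_1$ \\
12 & 18 & $\sQ(\PP^2,0,0)$, i.e.\ $X_6 \subset \PP(1,1,1,3,3)$ & two cones over $\PP^2$ \\
13 & 18 & $\sB(\PP^3, \text{quadric}, \text{line})$ & one $A_1$-line \\
14 & 20 & $\sQ(\FF_0,f,f)$ & two $A_1$-lines \\
15 & 20 & $\sQ(\FF_0,f,f')$ & two $A_1$-lines \\
16 & 20 & $\sQ(\FF_1,f,f)$ & two $A_1$-lines \\
\hline
\end{tabular}
\medskip
\caption{The sixteen families and the singularities of their general members. Cones are anticanonical, and $f \neq f'$ are rulings.}
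\label{table}
\end{table}

Twelve of these families are K-semistable counterexamples to Prokhorov's conjecture. Combining the theorem with the solution of the Calabi problem for general smooth Fano threefolds \cite{book}, we get the following.

\begin{cor} \label{cor:main}
Exactly $95$ irreducible components of the K-moduli stack of Fano threefolds contain a Gorenstein variety. A non-smoothable K-semistable Gorenstein Fano threefold of degree $d$ exists if and only if $d \in \{6,8,10,14,16,18,20\}$.
\end{cor}

\subsection*{Idea of the proof of Theorem~\ref{thm:main}}
K-semistability is open, so it is enough to study a very general member $X$ of a component of $\cM$. The threefolds which are not anticanonically embedded as intersections of quadrics have explicit equations, and are treated in \S\ref{sec:scrolls}.

For the others we start from a converse to the obstruction of \cite{petracci}: if $X$ is cDV, then its singular locus consists of disjoint lines along which $X$ is equisingular (\S\ref{sec:generic}). Hence a singular $X$ has either such a line or a non-cDV point, and we project from it (\S\ref{sec:projection}). The exceptional divisor destabilises $X$ unless the curve sections of the image have genus at most $2$ in the case of a line, and at most $1$ in the case of a point. The image can then be identified, and $X$ is recovered from it by blowing up a curve. Finally, in \S\ref{sec:existence} we find a K-semistable member of each family that is left.

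\subsection*{Relation to earlier work}
The closest result is due to Kaloghiros--Liu--Petracci--Zhao \cite[Theorems~3.10 and~3.11]{klpz}, who prove that a K-semistable Gorenstein Fano threefold of degree at least $22$ has no singular line and is smoothable. In that range the local volume bounds allow only hypersurface singularities. Theorem~\ref{thm:main} covers all degrees and shows that $22$ is sharp. From \cite{klpz} we take the idea of using Beauville's argument \cite{beauville} to remove singular curves other than lines.

The K-stability of the hyperelliptic families was settled by Abban--Cheltsov--Dubouloz--Fujita--Kishimoto--Park \cite{hyperelliptic}. We use their theorem, which gives the K-semistability of Nos.~1--4, and their device of choosing a member whose automorphisms fix no fibre of a pencil. Nos.~1--9 appear in the lists of Cheltsov--Przyjalkowski--Shramov \cite{cps}, and the resolutions of Nos.~5 and~13 fall under the classification in \cite{jpr}. Projections from singular points go back to Fano; see \cite{prokhorov_rationality} for their use in rationality questions. Deforming the target of one crepant contraction at a time is the method of Gross \cite{gross} for Calabi--Yau threefolds. The reduction to a surface in Lemma~\ref{lemma:Q} is similar to \cite{casagrande_druel, mallory}.

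\subsection*{Notation and conventions}
We work over $\CC$. A \emph{(weak) Fano threefold} is a projective threefold with Gorenstein canonical singularities and ample (nef and big) anticanonical divisor. This divisor is denoted by $H$, on $X$ and on all its crepant models, and $H^3 = 2g-2$. A \emph{line} is a smooth rational curve of $H$-degree $1$. We use Reid's characterisation \cite{reid} of cDV points: a Gorenstein canonical point is cDV if and only if it is not the centre of a crepant divisor.

For a prime divisor $v$ over $X$, we denote by $A(v)$ its log discrepancy and we set $S(v) = \frac{1}{H^3}\int_0^\infty \vol(H - tv)\,dt$. Then $X$ is K-semistable if and only if $S(v) \leq A(v)$ for all $v$ \cite{fujita, li}. Given an algebraic subgroup of $\Aut X$, it is enough to test the invariant $v$ \cite{zhuang}. K-semistability is open in families \cite{blx}.

\section{Generic threefolds and their singular lines} \label{sec:generic}

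\begin{definition}
A Fano threefold is \emph{generic} if it is a very general point of an irreducible component of $\cM$. A line in a Fano threefold $X$ is a \emph{Du Val line} if, analytically near each of its points, $X$ is the product of the line and of a Du Val singularity. It is an \emph{$A_n$-line} if this singularity is $A_n$.
\end{definition}

Only countably many irreducible families will be considered. So a generic threefold which lies in the closure of one of them is a general member of it. In particular, a smoothable generic threefold is smooth. By Kawamata--Viehweg vanishing, a deformation of a weak Fano threefold induces a deformation of its anticanonical model.

Suppose that a weak Fano threefold has hypersurface singularities of multiplicity $2$ along a line $\ell$. Let $N$ be the normal bundle of $\ell$, which has rank $3$, and let $\cL$ be the restriction to $\ell$ of $\cT^1 = \mathcal{E}xt^1(\Omega^1, \cO)$, which is a line bundle. The quadratic parts of the local equations give a section $q$ of $\Sym^2 N^\vee \otimes \cL$. By adjunction $1 = 2 + \deg N - \deg \cL$. Thus
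\begin{equation} \label{eq:degrees}
\deg N = \deg \cL - 1, \qquad \det q \in \rH^0(\ell, \cO(\deg \cL + 2)).
\end{equation}

\begin{lemma} \label{lemma:local}
Let $X$ be a Fano threefold.
\begin{enumerate}
\item[(i)] If the singular locus of $X$ consists of $A_1$-lines and $A_2$-lines, or of cones over $\PP^2$ and $\FF_1$, then every deformation of $X$ over a reduced germ is locally trivial.
\item[(ii)] If the singularities of $X$ are isolated, toric and smoothable, then $X$ is smoothable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Along an $A_1$-line $q$ is non-degenerate, so $\cT^1 = \cL = \cO(-2)$ by \eqref{eq:degrees}. Along an $A_2$-line the kernel of $q$ is a line bundle $K$, and $q$ is non-degenerate on $N/K$. Hence $\deg N - \deg K = \deg \cL$ and $K = \cO(-1)$. The cubic terms give $K^{\otimes 3} \simeq \cL$, so $\cT^1$ is an extension of $\cL = \cO(-3)$ by $\cL \otimes K^\vee = \cO(-2)$. In both cases $\rH^0(\cT^1) = 0$ and \cite[Lemma~2.5]{petracci} applies. The versal base of the cone over $\PP^2$ or $\FF_1$ is supported at a point \cite{altmann}.

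(ii) On a variety with toric singularities the graded pieces of the Du Bois complex are the sheaves of reflexive forms. So the Akizuki--Nakano theorem of \cite[Expos\'e~V]{gnpp} gives $\rH^2(\cT_X) = \rH^2(\Omega^{[2]}_X(H)) = 0$, and all deformations of the singularities extend to $X$.
\end{proof}

\begin{proposition} \label{prop:lines}
Let $X$ be a generic Fano threefold with cDV singularities and with $\vert H \vert$ free. Then the singular locus of $X$ is a disjoint union of Du Val lines. Moreover, $X$ has a crepant resolution $Y$ whose exceptional locus is a union of $\PP^1$-bundles over these lines, and $Y$ is the only terminal crepant model of $X$.
\end{proposition}

The proof compares the numbers of moduli of different crepant models. For a weak Fano threefold $X'$ with hypersurface singularities we set
\[
\chi_{X'} = \sum\nolimits_i (-1)^i \dim \Ext^i(\Omega^1_{X'}, \cO_{X'}).
\]

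\begin{lemma} \label{lemma:chi}
Let $Y$ be a smooth weak Fano threefold and let $\pi \colon Y \to X'$ be the contraction of a $K$-trivial extremal ray. Assume that $\pi$ is small, or that it contracts a divisor $E$ onto a line $\ell$ with irreducible general fibre and $E \to \ell$ is not a $\PP^1$-bundle. Then $\chi_Y > \chi_{X'}$.
\end{lemma}

\begin{proof}
The threefold $X'$ is cDV. By Riemann--Roch, $\chi = \frac12 H^3 - 19 + \frac12 c_3$ on both $Y$ and $X'$, where $c_3$ refers to the virtual tangent bundle. If $\pi$ is small, then $c_3(X')$ is the topological Euler number $e(X')$ minus the sum of the Milnor numbers, whereas $c_3(Y) = e(Y) > e(X')$.

In the second case $X'$ is generically of type $A_1$ along $\ell$. The blow-up of $\ell$ is normal and its exceptional divisor is the integral conic bundle $\{ q = 0 \}$, so this blow-up is $Y$. As $E$ has a singular fibre, \eqref{eq:degrees} gives $\deg \cL \geq -1$.

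Embed $X'$ in a smooth variety $P$ with normal bundle $\cN$. There is an exact sequence $0 \to N \to N_{\ell/P} \to \cN \vert_\ell \to \cL \to 0$. Locally, $X'$ is cut out by some coordinates and by one equation of multiplicity $2$ along $\ell$. Therefore the normal bundle of $Y$ in the blow-up of $P$ along $\ell$ is the kernel of $\pi^* \cN(-E) \to \pi^* \cL(-E) \vert_E$. The formula for the tangent bundle of a blow-up now gives, in the Grothendieck group of $Y$,
\[
[\cT_Y] - \pi^* [\cT_P \vert_{X'}] + \pi^* [\cN] = [\cO_E(E)] - [\pi^* N] + [\pi^* \cL] + [\pi^* \cL(-E)],
\]
where the terms on the right are sheaves on $E$. We have $\chi(\cO_E(E)) = \chi(\cO_E(-H)) = 0$ by Serre duality. So
\[
\chi_Y - \chi_{X'} = -\chi(N) + \chi(\cL) + \chi(\cL \otimes N^\vee) = 2 \deg \cL + 3 > 0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lines}]
Let $Y \to X$ be a $\QQ$-factorial terminal crepant model. As $X$ is generic, $\Def Y$ dominates the component of $\cM$ through $X$. By Minagawa \cite{minagawa}, a $\QQ$-factorial terminal weak Fano threefold is unobstructed and smoothable. So we may assume that $Y$ is smooth and that, for a smooth $\Sigma \in \vert H \vert$, the pair $(Y, \Sigma)$ is very general among its deformations.

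No divisor of $Y$ is contracted to a point. So the hard Lefschetz theorem holds for $H$ \cite{dcm}, and $\rH^1(\Omega^1_Y) \to \rH^1(\Omega^1_\Sigma)$ is injective. The dual map is the coboundary $\rH^1(\cT_\Sigma) \to \rH^2(\Omega^2_Y)$ of
\[
0 \longrightarrow \Omega^2_Y \longrightarrow \cT_Y(-\log \Sigma) \longrightarrow \cT_\Sigma \longrightarrow 0.
\]
Hence $\rH^2(\cT_Y(-\log \Sigma)) = 0$, and so $\rH^2(\cT_Y) = 0$. As in \cite{beauville}, it also follows that $\Def(Y,\Sigma)$ is smooth over the space of those deformations of the K3 surface $\Sigma$ which preserve $\Pic Y$. Therefore $(\Pic \Sigma)_\QQ = (\Pic Y)_\QQ$.

An exceptional prime divisor $E_i$ cuts out on $\Sigma$ a union of $(-2)$-curves which are numerically equivalent on $Y$, hence on $\Sigma$. So there is only one of them, say $f_i$. This means that $E_i$ is contracted onto a line, with irreducible general fibre $f_i$. The matrix $(-E_i \cdot f_j)$ is a Cartan matrix of ADE type.

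Let $Y \to X'$ be the contraction of an extremal ray over $X$, and write $\mu = \dim \Def - \dim \Aut$. A Fano threefold has only countably many crepant models, so $\mu(X') \leq \mu(X) \leq \mu(Y) = -\chi_Y$. The space $\Ext^3(\Omega^1_{X'}, \cO_{X'})$ is dual to $\rH^0(\Omega^1_{X'}(-H))$. This vanishes, because $\Omega^1_{X'}$ is torsion free and $\rH^0(\Omega^1_Y) = 0$. Since $\Ext^2(\Omega^1_{X'}, \cO_{X'})$ is an obstruction space, we get $\mu(X') \geq -\chi_{X'}$. Thus $\chi_Y \leq \chi_{X'}$. By Lemma~\ref{lemma:chi}, the ray is spanned by the fibre $f_i$ of a $\PP^1$-bundle $E_i$. In particular there are no small contractions, so $Y$ is the only terminal crepant model.

Some effective combination of these $\PP^1$-bundles is negative on all extremal rays over $X$, so their union is the exceptional locus. Two of them have no common fibre, because the $f_i$ are numerically distinct. So they are disjoint or meet transversally along a section. Consequently the singular lines are disjoint, and the slices of $X$ transverse to one of them are Du Val singularities with constant Dynkin diagram. Such a family is locally trivial.
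\end{proof}

\section{Threefolds in scrolls} \label{sec:scrolls}

\begin{setup} \label{set:scrolls}
Let $\FF(d_1, \dots, d_n)$ be the projectivisation of $\bigoplus \cO_{\PP^1}(d_i)$, where $d_1 \geq \cdots \geq d_n$, and put $d = \sum d_i$. Let $M$ be the tautological class and let $L$ be a fibre. There are coordinates $t_0, t_1 \in \rH^0(L)$ and $x_i \in \rH^0(M - d_i L)$. A section of $aM - bL$ is a form of degree $a$ in the $x_i$, in which the coefficient of $x^\alpha$ is a binary form of degree $\sum \alpha_i d_i - b$.

The family $\sH(d_1,d_2,d_3)$ consists of the anticanonical models of the weak Fano double covers $V \to \FF(d_1,d_2,d_3)$ branched in $\vert 4M - (2d-4)L \vert$. The family $\sT(d_1,\dots,d_4)$ consists of those of the weak Fano divisors $V \in \vert 3M - (d-2)L \vert$ in $\FF(d_1,\dots,d_4)$. In both cases $H = M$, and $H^3$ is $2d$ and $2d+2$ respectively.
\end{setup}

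\begin{lemma} \label{lemma:scroll_singularities}
The general members of Nos.~1--9 have the singularities given in Table~\ref{table}. The general members of the following families are smoothable:
\begin{gather*}
\sH(2,1,0), \quad \sH(2,2,0), \quad \sH(3,2,0), \quad \sH(4,0,0), \\
\sT(1,1,1,0), \quad \sT(2,1,1,0), \quad \sT(3,1,1,0), \quad \sT(2,2,1,0), \quad \sT(2,2,2,0).
\end{gather*}
\end{lemma}

\begin{proof}
By Bertini's theorem we only need to inspect $V$ over the base locus of the linear system. Let $C = \{ x_1 = \cdots = x_{n-1} = 0 \}$; this curve has degree $d_n$.

For $\sH(2,1,0)$, $\sT(1,1,1,0)$, $\sT(2,1,1,0)$ and $\sT(3,1,1,0)$, the threefold $V$ is smooth and only $C$ is contracted. So $X$ is terminal and \cite{namikawa} applies.

In the following cases $V$ is singular only along $C$. We list the quadratic part of the equation in the chart $x_n = 1$. Blowing up $C$ is a crepant resolution with the indicated exceptional divisor.
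\[
\begin{array}{lll}
\sH(2,2,0), \ \sH(2,2,1) & y^2 = x_1 x_2 & \FF_0 \\
\sH(3,1,0) & y^2 = x_1 x_2 & \FF_1 \\
\sT(2,2,2,0), \ \sT(2,2,2,1) \quad & x_1 x_3 = x_2^2 & \FF_0 \\
\sT(3,2,1,0) & x_1 x_3 = x_2^2 & \FF_1 \\
\sT(2,2,1,0) & x_1 x_3 = t_0 x_2^2 \quad & \text{del Pezzo of degree } 7
\end{array}
\]
If $d_n = 1$, then $C$ is an $A_1$-line. If $d_n = 0$, then $X$ has one singular point, which is analytically the cone over the exceptional divisor \cite[Proposition~5.4]{gross}. The cones over $\FF_0$ and over the del Pezzo surface of degree $7$ are smoothable \cite{altmann}, so Lemma~\ref{lemma:local}(ii) applies to them.

For $\sH(3,2,0)$ the singular locus of $V$ is again $C$. Near $C$, the threefold $V$ lies in the total space of $\cO(-3) \oplus \cO(-2) \oplus \cO(-3)$ and has equation
\begin{equation} \label{eq:cusp}
y^2 = x_1^2 + x_2^3 + (\text{terms of higher weight}),
\end{equation}
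where $x_1, x_2, y$ have weights $3,2,3$. The higher terms lie in the Jacobian ideal $(x_1, x_2^2)$, so they can be removed by an automorphism of the formal neighbourhood of $C$. What is left is the quotient of the total space of $\cO(-1)^{\oplus 2}$ by $\boldsymbol{\mu}_3$, acting with weights $(1,-1)$. Hence the singularity of $X$ is $\{ z_1 z_2 = z_3 z_4 \} / \boldsymbol{\mu}_3$ with weights $(1,-1,1,-1)$. It is isolated, toric, and smoothed by $z_1 z_2 - z_3 z_4 = s$. So Lemma~\ref{lemma:local}(ii) applies.

A member of $\sH(4,0,0)$ is a hypersurface $X_{12} \subset \PP(1,1,4,4,6)$. Equivalently it is a complete intersection $X_{2,6} \subset \PP(1,1,1,2,2,3)$, which deforms to a smooth sextic in $\PP(1,1,1,2,3)$.

Nos.~1 and~5 are quasi-smooth, with singular locus $\PP(3,3)$ and $\PP(2,2)$ respectively. In No.~4 the branch divisor is the union of $\{ x_1 = 0 \}$ and of a smooth surface, and these meet transversally along three disjoint lines. In No.~6, $V$ is smooth and the surface $\{ x_1 = x_2 = 0 \} \simeq \FF_0$ is contracted onto a line. In No.~9 the equation is $x_1 x_3 x_4 + x_2^2(x_3 + x_4)$ modulo $(x_1^2, x_1 x_2, x_2^3)$, and the two lines are $\{ x_1 = x_2 = x_3 x_4 = 0 \}$.
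\end{proof}

\begin{proposition} \label{prop:scrolls}
Let $X$ be a singular, generic, K-semistable Fano threefold. If $\vert H \vert$ does not embed $X$ as an intersection of quadrics, then $X$ is a general member of one of Nos.~1--9.
\end{proposition}

\begin{proof}
\emph{Suppose that $\vert H \vert$ has base points.} We use the work of Jahnke--Radloff \cite[Theorem~1.1 and \S6]{jr}. If $H^3 \geq 6$, the image of $X$ is the image of a scroll $\FF(d_1,d_2)$ with $d_1 + d_2 = g$. Its lines give a mobile pencil $\vert F \vert$ on $X$ such that $H^2 \cdot F = 1$ and $H - d_1 F$ is effective. Then $\vol(H - tF) \geq H^3 - 3t$, so $1 \geq S(F) \geq H^3/6$. Hence $H^3 = 6$ and $H - 2F$ is not big, which forces $d_1 = d_2 = 2$. In this case $X$ is the product of $\PP^1$ and a del Pezzo surface of degree $1$, and is smoothable.

If $H^3 \leq 4$ there are three possibilities. Two are smoothable: $X_{2,6} \subset \PP(1^4,2,3)$, and the blow-up of a sextic in $\PP(1^3,2,3)$ along a complete intersection curve of genus $1$. In the third, $X$ is the anticanonical model of the blow-up along $\{ x_1 = x_2 = y = 0 \}$ of a double cover
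\[
y^2 = x_1 x_3^3 + a_1 x_1 x_3^2 + a_2 x_1 x_3 + a_4
\]
of $\FF(3,0,-1)$, where $a_i$ has degree $i$ in $x_1, x_2$. Put $z = x_1 x_3$ and $w = x_1 y$. The relative anticanonical model over $\PP^1$ of this blow-up is
\[
w^2 = z^3 + a_1 x_1 z^2 + a_2 x_1^2 z + a_4 x_1^2.
\]
For general $a_i$ it is singular only along the contracted curve $\{ x_1 = z = w = 0 \}$, where it has the form \eqref{eq:cusp}. So $X$ is smoothable here too.

\emph{Suppose that $\vert H \vert$ is free but not very ample.} These threefolds form the families $H_1, \dots, H_{47}$ of \cite[Theorem~1.5]{cps}. By \cite[Main Theorem]{hyperelliptic}, only $H_1, \dots, H_{13}$ and $H_{17}$ have K-semistable members. Among these, the families without smooth members are
\[
H_5, \ H_7, \ H_8, \ H_{10}, \ H_{11}, \ H_{12}, \ H_{13}, \ H_{17},
\]
and their triples $(d_1,d_2,d_3)$ are
\[
(2,1,0), \ (2,2,0), \ (2,2,1), \ (3,0,0), \ (3,1,0), \ (3,1,1), \ (3,2,0), \ (4,0,0).
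\]
Lemma~\ref{lemma:scroll_singularities} leaves Nos.~1--4.

\emph{Suppose that $H$ is very ample.} By \cite[Theorem~1.6]{cps}, $X$ is a complete intersection in $\PP^4$ or $\PP^5$, hence smoothable, or it belongs to No.~5, or to some $\sT(d_1,\dots,d_4)$ with $d \geq 3$ and $d_4 \geq 0$. In the last case give the $x_i$ integer weights $w_i$. Let $w = \sum w_i$, and let $\omega$ be the lowest weight of a monomial in the equation $\varphi$ of $V$. We have
\[
\rH^0(X, kH) = \rH^0(kM) \, / \, \varphi \cdot \rH^0((k-3)M + (d-2)L),
\]
so degenerating $\varphi$ to its part of weight $\omega$ gives a test configuration of $X$. Summing over monomials, we see that the total weight in degree $k$ is
\[
\Bigl( 3 \sum w_i d_i + (2d+2) w - d \omega \Bigr) \frac{k^4}{24} + O(k^3).
\]
By adjunction, the relative anticanonical bundle of the degeneration of $V$ is $M$ twisted by a character of weight $w - \omega$. So the Futaki invariant is a positive multiple of
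\[
w - \omega - \frac{3 \sum w_i d_i + (2d+2) w - d \omega}{8d+8},
\]
and K-semistability gives
\begin{equation} \label{eq:futaki}
3 \sum w_i d_i \leq (6d+6) w - (7d+8) \omega.
\end{equation}

For $w_i = d_i$ we have $\omega \geq d-2$, and we get $3 \sum d_i^2 \leq 16 + 12 d - d^2$. Moreover $3 d_2 \geq d - 2$, since $x_1$ does not divide $\varphi$. The solutions are:
\[
\begin{array}{ll}
d = 3: & (1,1,1,0), \ (2,1,0,0); \\
d = 4: & (1,1,1,1), \ (2,1,1,0), \ (2,2,0,0), \ (3,1,0,0); \\
d = 5: & (2,1,1,1), \ (2,2,1,0), \ (3,1,1,0), \ (3,2,0,0), \ (4,1,0,0); \\
d = 6: & (2,2,1,1), \ (2,2,2,0), \ (3,2,1,0); \\
d = 7: & (2,2,2,1), \ (3,2,1,1), \ (3,2,2,0); \\
d = 8: & (2,2,2,2).
\end{array}
\]
The types $(3,1,0,0)$, $(3,2,0,0)$ and $(4,1,0,0)$ violate \eqref{eq:futaki} for the weights $(2,1,0,0)$, for which $\omega \geq 2$. The type $(3,2,2,0)$ violates it for the weights $(1,0,0,-1)$, for which $\omega \geq 0$. For $(1,1,1,1)$, $(2,1,1,1)$, $(2,2,1,1)$ and $(2,2,2,2)$ the general $X = V$ is smooth. For $(2,1,0,0)$ the singularities of the general $V$ are two nodes, and the fibres of $V \to X$ have dimension at most $1$. So $X$ is cDV and has a singular terminal crepant model, and it is not generic by Proposition~\ref{prop:lines}. Lemma~\ref{lemma:scroll_singularities} now leaves Nos.~6--9.
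\end{proof}

\section{Intersections of quadrics} \label{sec:projection}

\begin{setup} \label{set:blowups}
Let $W$ be a smooth projective threefold and let $E \subset W$ be a smooth rational surface such that $M = -K_W - E$ is free and big. Let $f \in \Pic E$ be zero or the class of a ruling. Let $Y$ be the blow-up of $W$ along a divisor $\Gamma \in \vert (-K_W) \vert_E - f \vert$ of $E$. We keep the name $E$ for the strict transform. Then
\[
H = M + E, \qquad H \vert_E = f.
\]
The singularities of $Y$ have the form $xy = \gamma(z,w)$, where $\gamma$ is an equation of $\Gamma$, and they lie outside $E$. So $Y$ is a weak Fano threefold. The family of the anticanonical models is denoted by $\sB(W,E,f)$.

Let $B$ be $\PP^2$, $\FF_0$ or $\FF_1$, and let $f_+, f_- \in \Pic B$ be both zero or both rulings. Take $W = \PP_B(\cO(-K_B) \oplus \cO(f_-))$, and let $E$ be the section with normal bundle $-K_B - f_-$. We write $\sQ(B, f_+, f_-)$ for $\sB(W,E,f_+)$. Here $Y$ is the conic bundle $u_+ u_- = \gamma$ over $B$, where $\gamma \in \rH^0(-2K_B - f_+ - f_-)$. It has two disjoint sections $E_\pm$ at infinity, with $H = -K_B + E_+ + E_-$ and $H \vert_{E_\pm} = f_\pm$.
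\end{setup}

In Nos.~10--16 the general $\Gamma$ is smooth and the $H$-trivial curves lie in $E$, or in $E_+ \cup E_-$. This gives the singularities in Table~\ref{table}. Nos.~7 and~8 also fit into Setup~\ref{set:blowups}. Their equation is $x_4 q + c = 0$ with $q, c$ forms in $x_1,x_2,x_3$, and one takes $W = \FF(d_1,d_2,d_3)$, $E = \{ q = 0 \}$ and $\Gamma = \{ q = c = 0 \}$.

\begin{proposition} \label{prop:quadrics}
Let $X \subset \PP^{g+1}$ be a singular, generic, K-semistable Fano threefold which is anticanonically embedded as an intersection of quadrics. Then $X$ is a general member of one of Nos.~10--16.
\end{proposition}

We fix such an $X$ for the rest of this section, and split the proof into four lemmas. If $g \leq 5$, then $X$ is a complete intersection, hence smoothable. So $H^3 \geq 10$.

\begin{setup} \label{set:projection}
If $X$ has a non-cDV point, let $Z$ be such a point. Otherwise let $Z$ be one of the Du Val lines given by Proposition~\ref{prop:lines}. Put $\epsi = \dim Z$.

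The blow-up of $Z$ is crepant, provided that we use a weighted blow-up when $Z$ is a double point \cite[Theorem~2.11]{reid}. Let $Y$ be a terminal crepant model which dominates it, and let $E$ be the pull-back to $Y$ of the exceptional divisor. A component of $E$ has log discrepancy $1$, so K-semistability gives
\begin{equation} \label{eq:beta}
\int_0^\infty \vol(H - tE)\,dt \leq H^3.
\end{equation}
For a double point we would have $E^3 \leq 2$ and $\vol(H - tE) \geq H^3 - 2t^3$, which contradicts \eqref{eq:beta}. So the blow-up is the ordinary one. The system $\vert M \vert = \vert H - E \vert$ is free and defines the projection $\pi \colon Y \to W \subset \PP^{g - \epsi}$ from $Z$. As $X$ is cut out by quadrics, the fibres of the projection are linear. A Fano threefold is not covered by lines, so $\pi$ is birational.

Let $m = M^2 \cdot E$; for $\epsi = 0$ this is the multiplicity of $Z$. Let $p$ be the genus of the intersection $C$ of two general members of $\vert M \vert$. Put $G = K_Y + 2M = H - 2E$. From $H^2 \cdot E = 0$, $H \cdot E^2 = -2\epsi$ and $2p - 2 = G \cdot M^2$ we get
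\begin{equation} \label{eq:numbers}
E^3 = m - 4\epsi, \qquad M^3 = m + 2p - 2, \qquad H^3 = 2(m + p + \epsi - 1).
\end{equation}
\end{setup}

\begin{lemma} \label{lemma:genus}
We have $h^0(G) = p$ and $p \leq 1 + \epsi$.
\end{lemma}

\begin{proof}
By Kawamata--Viehweg vanishing, $K_Y + M = -E$ has no cohomology, and $\rH^1(K_Y) = \rH^2(K_Y) = 0$. Restricting twice, we get $\rH^0(G) \simeq \rH^0(K_C)$.

Assume $p \geq 1$. Then $\vert K_C \vert$ is free, so the mobile part $F$ of $\vert G \vert$ satisfies $M^2 \cdot F = 2p-2$. For $t \leq 1$ the divisor $H - tE$ is nef, and \eqref{eq:numbers} gives
\[
\int_0^1 \vol(H - tE)\,dt = H^3 - \epsi - \frac{m}{4}.
\]
For $1 \leq t \leq 2$ we have $H - tE = (2-t)M + (t-1)G$. Passing to a model where the mobile part is free, we obtain
\[
\vol(H - tE) \geq (2-t)^3 M^3 + 3(2-t)^2(t-1)(2p-2).
\]
The integral of the right hand side over $[1,2]$ is $m/4 + p - 1$. Now apply \eqref{eq:beta}.
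\end{proof}

When $p = 1$, a general curve section of $W$ is an elliptic normal curve. Then $W$ is a del Pezzo variety of degree $m$: it is normal and arithmetically Cohen--Macaulay, and $-K_W = 2M$ \cite[\S6]{takao_fujita}.

\begin{lemma} \label{lemma:point}
If $Z$ is a point, then $X$ is a general member of No.~11 or No.~12.
\end{lemma}

\begin{proof}
Let $\widehat{W} \subset \PP^{g+1}$ be the cone over $W$ with vertex $Z$. Some quadric contains $X$ but not $\widehat{W}$, so $H^3 \leq 2 M^3$. By \eqref{eq:numbers} and Lemma~\ref{lemma:genus} we get $p = 1$, $m = g - 1 \geq 5$ and $H^3 = 2M^3$. Therefore $X$ is a quadric section of $\widehat{W}$.

Since $X$ is generic, a general quadric section of $\widehat{W}$ also has a point of multiplicity $m$. By Bertini's theorem $\widehat{W}$ has multiplicity $m = \deg \widehat{W}$ there, so this point is a vertex. Thus $\widehat{W}$ is a cone, with a line as vertex, over a del Pezzo surface $B$ of degree $m$. The surface $B$ has Du Val singularities, because the general quadric section is canonical. So $B$ is smoothable, and we may assume that it is smooth.

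If $B$ is neither $\PP^2$ nor $\FF_1$, then it is a hyperplane section of a smooth del Pezzo threefold. The cone $\widehat{W}$ deforms to the cone over this threefold, whose general quadric section is smooth. This is impossible, as $X$ is not smoothable. Hence $B$ is $\PP^2$ or $\FF_1$, and the general quadric section has equation $u_+ u_- = \gamma$ with $\gamma \in \rH^0(-2K_B)$.
\end{proof}

\begin{lemma} \label{lemma:A1}
If $Z$ is a line, then it is an $A_1$-line.
\end{lemma}

\begin{proof}
If a K-semistable Fano threefold has a quotient singularity of order $r$, then $H^3 \leq 64/r$ \cite[Theorem~3]{liu}. As $H^3 \geq 10$, the line $Z$ is an $A_n$-line, and $E = E_1 + \cdots + E_n$ is a chain of ruled surfaces. Since $E_i \vert_{E_i} = K_{E_i} + H$, we have $E_i^3 = 4$. Each curve $E_i \cap E_{i+1}$ is a line, so its normal bundle has degree $-1$. Hence $E^3 = 4n - 3(n-1)$ and $m = n + 7$. Then $2n + 14 \leq H^3 \leq 64/(n+1)$, so $n \leq 2$.

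Suppose $n = 2$, so that $H^3 \geq 18$. The self-intersections of $R = E_1 \cap E_2$ on the two surfaces add up to $-1$. We may assume that $R^2 = k \geq 0$ on $E_1$. Let $f$ be the fibre of $E_1$. A function on $X$ which vanishes to order $t$ along $E_1$ vanishes to order at least $t/2$ along $E_2$. Therefore $\vol(H - tE_1) \geq H^3 - 3 \int_0^t \vol(D_s)\,ds$, where
\begin{align*}
D_t &= \bigl( H - tE_1 - \tfrac{t}{2} E_2 \bigr) \big\vert_{E_1} = \tfrac{3t}{2} R + (1 + t - kt) f \\
&= \tfrac{t}{2} R + t M \vert_{E_1} + (1-t) f.
\end{align*}
For $t \leq 1$ this class is nef, and $D_t^2 = 3t + 3t^2 - \frac34 k t^2 \leq 3t + 3t^2$. For $t \geq 1$ the class $t D_1 - D_t$ is effective, so $\vol(D_t) \leq 6t^2$. We conclude that
\[
\int_0^{7/5} \vol(H - tE_1)\,dt \geq \tfrac75 H^3 - \int_0^1 \bigl( \tfrac92 t^2 + 3t^3 \bigr) dt - \int_1^{7/5} \bigl( \tfrac32 + 6t^3 \bigr) dt.
\]
The right hand side is $\frac75 H^3 - 7.1124$, which exceeds $H^3$. So $S(E_1) > 1 = A(E_1)$, a contradiction.
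\end{proof}

\begin{lemma} \label{lemma:line}
If $Z$ is an $A_1$-line, then $X$ is a general member of one of Nos.~10, 13, 14, 15, 16.
\end{lemma}

\begin{proof}
Now $Y$ is smooth, $m = 8$ and $H^3 = 16 + 2p$. The class $M \vert_E = -K_E$ is nef, so $E \simeq \FF_e$ with $e \leq 2$. Let $f$ be the fibre of $E \to Z$. Since $\rH^1(G) = 0$, the map $\rH^0(M) \to \rH^0(-K_E)$ is surjective. So $D = \pi(E)$ is the anticanonical model of $E$.

We first explain how to recover $X$. Suppose that $W'$ is a smooth crepant model of the normalisation of $W$, and that $W'$ contains $E$ as a member of $\vert {-K_{W'}} - M \vert$. Then $\rH^0(Y,H)$ is a subspace of $\rH^0(-K_{W'})$. It contains, with codimension $2$, the space $\rH^0(M)$ of the sections which vanish on $E$. Its restriction to $E$ is a pencil which defines $E \to Z$, so it has the form $\Gamma + \vert f \vert$. Thus $\rH^0(Y,H)$ consists of the sections which vanish on $\Gamma$, and $X$ belongs to $\sB(W',E,f)$.

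\emph{The case $p = 0$.} The threefold $W \subset \PP^8$ has minimal degree $6$, so it is swept out by a pencil of planes. The surface $D$ is cut out by quadrics, and the only moving curves of degree at most $2$ on it come from the rulings of $E$. So the planes are spanned by the conics of a ruling $f'$. Hence $W$ is the image of $W' = \FF(2+e,2,2-e)$, the map $W' \to W$ is small, and $E \in \vert 2M - 4L \vert$.

If $f' = f$, a general plane is mapped into $X$ by the cubics through a subscheme of length $6$ of a conic. Its image is a cubic surface in $\PP^3$, which is impossible as $X$ is cut out by quadrics. So $f' \neq f$, $e = 0$ and $W' = \PP^1 \times \PP^2$. This is No.~10.

\emph{The case $p = 1$.} Here $D$ is a hyperplane section of the del Pezzo variety $W$, so $W$ is cDV along $D$. The discrepancy divisor $G = \pi^* D - E$ of $\pi$ lies over $D$. A curve contracted to a point outside $D$ is disjoint from $E$, hence $H$-trivial. So the fibres over $W \smallsetminus D$ have dimension at most $1$, and $W$ is a cDV Fano threefold of degree $64$. On a generic deformation of $W$ the canonical class is divisible by $2$, so there are no lines. By Proposition~\ref{prop:lines} this deformation is smooth, hence it is $\PP^3$.

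As above, $\rH^0(Y,H)$ is the preimage of $\gamma \cdot \rH^0(f)$ under the surjection $\rH^0(W, 2M) \to \rH^0(-2K_E)$, for some $\gamma \in \rH^0(-2K_E - f)$. Along a one-parameter smoothing of $W$, the surface $D$ deforms to a smooth quadric. After a base change this family has a simultaneous resolution with central fibre $E$. The class $f$ extends. Its sections and $\gamma$ extend too, because $\rH^1(f) = \rH^1(-2K_E - f) = 0$. So $X \subset \PP^{11}$ is contained in a flat limit of members of No.~13. The Hilbert polynomials agree, so $X$ is this limit.

\emph{The case $p = 2$.} The mobile part of $\vert G \vert$ is a pencil $\vert F \vert$ with $M^2 \cdot F = 2$. Its general member is mapped onto an irreducible quadric surface. As $(G - E) \cdot M^2 < 0$, no member contains $E$. Also $M \cdot E \cdot F = 2 - M \cdot G \cdot F \leq 2$. So the mobile part of the pencil on $E$ is a ruling $f'$.

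Resolve the pencil to a morphism $\phi$ onto $\PP^1$. Let $\cE \subseteq \phi_* \cO(M)$ be the subsheaf generated by the global sections. It has rank $4$ and $h^0(\cE) = 11$, so $\deg \cE = 7$. It surjects onto $\cE_E = \phi_* \cO_E(-K_E)$, which has rank $3$ and degree $6$. Since $M^3 = 10$, the image $\widetilde{W}$ of $Y$ in $\PP(\cE)$ is defined by a section $q$ of $\Sym^2 \cE \otimes \cO(-4)$. The determinant of $q$ has degree $14 - 16 < 0$, so $q$ has generic rank $3$.

Let $\cE' \subset \cE$ be the rank $3$ subbundle of the linear forms which vanish at the vertex. Then $q$ is a generically non-degenerate section of $\Sym^2 \cE' \otimes \cO(-4)$, so $\deg \cE' \geq 6$. The plane of a smooth conic $f'$ misses the vertex. Hence $\cE' \to \cE_E$ is injective, and so it is an isomorphism. Therefore $\cE = \cE_E \oplus \cO(1)$, and $\widetilde{W}$ is the fibrewise cone over $E$. The map $\widetilde{W} \to W$ is small, and blowing up the curve of vertices gives the crepant model $W' = \PP_E(\cO(-K_E) \oplus \cO(f'))$. For $e \leq 1$ we get Nos.~14--16.

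If $e = 2$, then $f = f'$, and the negative section $\sigma$ has $\Gamma \cdot \sigma = -2$. So $\sigma \subseteq \Gamma$. The conic bundle $u_+ u_- = \gamma$, which is a crepant model of $X$, contains two surfaces over $\sigma$. Each has $H$-degree $1$, and they meet along an $H$-trivial curve disjoint from $E_\pm$. Every $H$-trivial curve disjoint from $E_\pm$ lies over $\sigma$, so this curve does not move. This contradicts Proposition~\ref{prop:lines}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quadrics}]
Combine Lemmas~\ref{lemma:point}, \ref{lemma:A1} and~\ref{lemma:line}.
\end{proof}

\section{K-semistable members} \label{sec:existence}

\begin{proposition} \label{prop:existence}
The general member of each family in Table~\ref{table} is K-semistable.
\end{proposition}

By openness, one K-semistable member in each family is enough. We begin by collecting the tools.

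\begin{setup} \label{set:AZ}
Let $V$ be a graded linear series on a smooth projective surface, containing an ample series, and let $w$ be a prime divisor over the surface. We denote by $n(V;w)$, $S(V;w)$ and $\tau(V;w)$ the asymptotic minimal, mean and maximal orders of vanishing along $w$. The position of the barycentre of the Okounkov body gives
\begin{equation} \label{eq:barycentre}
S(V;w) \leq \tfrac13 n(V;w) + \tfrac23 \tau(V;w).
\end{equation}
By \cite{zhuang_product}, on $\FF_0$ we have
\begin{equation} \label{eq:product}
S(\cO(a,b);w) \leq \tfrac12 \max\{a,b\} \, A(w).
\end{equation}
Let $\Lambda$ be an ample class and $c$ a ruling on $\FF_0$ or $\FF_1$. If $Z$ is a nef irreducible curve with $Z \cdot c > 0$, then
\begin{equation} \label{eq:horizontal}
S(\Lambda;Z) \leq \tfrac12 \Lambda \cdot c.
\end{equation}
Indeed, it is enough to take for $Z$ a nef section of minimal class, and then the inequality can be read off the polygon of $\Lambda$.

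Let $\Sigma$ be a smooth surface in the smooth locus of a weak Fano threefold $Y$. Let $V_t$ be the restricted linear series of $H - t\Sigma$ on $\Sigma$, and put
\[
S_\Sigma(w) = \frac{3}{H^3} \int_0^\infty S(V_t;w) \vol(V_t)\,dt.
\]
This is an average of the numbers $S(V_t;w)$. Let $v$ be a prime divisor over $Y$ with centre $Z$, and let $P \in Z \cap \Sigma$ be a point, not necessarily closed. The method of Abban--Zhuang \cite[\S3]{az} gives the following.
\begin{enumerate}
\item[(AZ)] Assume that $S(\Sigma) \leq 1$ or that $Z \not\subseteq \Sigma$. If $S_\Sigma(w) \leq A(w)$ for all $w$ over $\Sigma$ whose centre contains $P$, then $S(v) \leq A(v)$.
\end{enumerate}
Recall the reason. A basis type divisor compatible with $\Sigma$ and $v$ has the form $a\Sigma + \Omega$, where $a$ tends to $S(\Sigma)$. Inversion of adjunction shows that $(Y, \Sigma + \Omega)$ is asymptotically log canonical at $P$. When $Z \not\subseteq \Sigma$, the value of $a$ is irrelevant.
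\end{setup}

\begin{lemma} \label{lemma:Q}
The general members of Nos.~11, 12, 14, 15, 16 are K-semistable.
\end{lemma}

\begin{proof}
The group $\GG_\mathrm{m}$ acts on $u_+ u_- = \gamma$. Let $v$ be an invariant prime divisor over $X$, and let $w$ be its restriction to $\CC(B)$; this valuation is trivial or divisorial. Trivialise all line bundles near the centre of $w$, and let $\eta$ be a local generator of $\omega_B$. Put $\Lambda^\pm_t = (1-t)(-K_B) + t f_\pm$. The weight spaces of $\rH^0(kH)$ consist of the sections
\[
s = a \, u_\pm^j \, (\eta \wedge d \log u_+)^{-k}, \qquad a \in \rH^0(B, k \Lambda^\pm_{j/k}), \quad 0 \leq j \leq k.
\]
The log discrepancy of $v$ with respect to the form $\eta \wedge d \log u_+$ is $A(w)$. So $v(s) = w(a) + j v(u_\pm) + k(A(v) - A(w))$. Averaging, and using $v(u_+) + v(u_-) = w(\Gamma)$, we get
\[
A(v) - S(v) = A(w) - c \, w(\Gamma) - \bar{S}(w),
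\]
where
\[
c = \frac12 \int_0^1 t\,d\nu, \qquad \bar{S}(w) = \frac12 \sum_\pm \int_0^1 S(\Lambda_t^\pm;w)\,d\nu,
\]
and $\nu$ is the probability measure proportional to $\vol(\Lambda^\pm_t)\,dt$. If $f_\pm = 0$, its density is proportional to $(1-t)^2$ and $c = 1/8$. Otherwise it is proportional to $(1-t)(2-t)$ and $c = 3/20$.

As $\Gamma$ is smooth, $w(\Gamma) \leq A(w)$. For No.~12 we have $\bar{S}(w) \leq \frac34 A(w)$, since $\PP^2$ is K-semistable. For Nos.~14 and~15, \eqref{eq:product} gives $S(\Lambda^\pm_t;w) \leq (1 - t/2) A(w)$, so $\bar{S}(w) \leq (1-c) A(w)$. This settles these three cases.

Let $B = \FF_1$, with negative section $\sigma$. Let $P$ be a closed point of the centre of $w$, and let $f$ be the fibre through $P$. For general $\Gamma$ we have $(\Gamma \cdot f)_P \leq 2$, and $(\Gamma \cdot f)_P \leq 1$ if $P \in \sigma$. The polygon of $\Lambda = \Lambda^\pm_t$ is
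\[
\{ x_0 \leq x \leq x_1, \ 0 \leq y \leq x \}, \qquad x_0 = \Lambda \cdot \sigma, \quad x_1 = x_0 + \Lambda \cdot f.
\]
The order of vanishing along $f$ is $y$. The order at $P$ of the leading term is $x - x_0$ if $P \in \sigma$, and $x_1 - x$ otherwise. The averages of these three functions are:
\[
\begin{array}{c|ccc|c}
 & y & x - x_0 & x_1 - x & c \\
\hline
\text{No.~11} & 13/16 & 7/8 & 5/8 & 1/8 \\
\text{No.~16} & 9/10 & 4/5 & 3/5 & 3/20
\end{array}
\]
The first average is at most $1$, the second is at most $1 - c$, and the third is at most $1 - 2c$. Apply inversion of adjunction along $f$, as in (AZ), to the sum of $c\Gamma$ and of an average of basis type divisors compatible with $f$ and $w$. This gives $c \, w(\Gamma) + \bar{S}(w) \leq A(w)$.
\end{proof}

\begin{lemma} \label{lemma:13}
No.~13 has a K-semistable member.
\end{lemma}

\begin{proof}
Write $\PP^3 = \PP(\CC^2 \otimes \CC^2)$ and $E = \PP^1_x \times \PP^1_y$. Take $\Gamma = \{ x_0^2 x_1^2 (y_0^3 + y_1^3) = 0 \}$. It is preserved by $(\GG_\mathrm{m} \rtimes \boldsymbol{\mu}_2) \times \mathfrak{S}_3$, where the two factors act on $x$ and on $y$. This group fixes no point of $\PP^3$. An irreducible $\GG_\mathrm{m}$-invariant curve is one of the two lines $\{ x_i = 0 \} \subset E$, or a line joining them. The former two are exchanged, and none of the latter is $\mathfrak{S}_3$-invariant. So an invariant prime divisor over $X$ is the strict transform $F \subset Y$ of a surface, say of degree $k$. We have $k \geq 2$, since no plane is invariant.

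For $F = E$ we have
\[
S(E) = \frac{1}{18} \left( \int_0^1 (18 - 6t^2 - 4t^3)\,dt + \int_1^2 (4-2t)^3\,dt \right) = \frac{17}{18}.
\]
Let $F \neq E$, and write $H \sim_\QQ t F + aE + \Omega$, with $a \geq 0$ and $\Omega$ effective and not containing $E$. Since $S(F)$ is at most $3/4$ of the pseudo-effective threshold, it suffices to show that $t \leq 4/3$. Comparing degrees gives $kt + 2a \leq 4$, so we may assume $k = 2$. Then $F$ contains none of the three lines $\{ y_0^3 + y_1^3 = 0 \}$, as otherwise it would contain all of them. Intersecting with a general line $\{x\} \times \PP^1_y$ gives $1 \geq 2t - a \geq 3t - 2$. So $t \leq 1$.
\end{proof}

\begin{lemma} \label{lemma:5}
No.~5 has a K-semistable member.
\end{lemma}

\begin{proof}
Take $X = \{ x_0 y_0^2 + x_1 y_0 y_1 + x_2 y_1^2 + x_0^5 + x_1^5 + x_2^5 = 0 \}$. The blow-up $Y$ of the singular line is a smooth conic bundle over $\PP^2$. We have $H = 2h + E$, where $h$ is the pull-back of a line. The divisor $E \simeq \FF_0$ is a double cover of $\PP^2$ branched along a conic. The dihedral group of order $10$ acts on $Y$. Its only fixed point in $\PP^2$ is $(0:1:0)$, and the fibre over this point is smooth. Let $Z$ be the centre on $Y$ of an invariant prime divisor.

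Suppose $Z \subseteq E$. The divisor $H - tE$ is nef for $t \leq 1$ and is not big for $t = 1$. So $S(E) = 7/10$, and $V_t$ is the complete series of bidegree $(2t, 1+t)$. We conclude by \eqref{eq:product} and (AZ).

Otherwise $Z$ contains a closed point $P \notin E$ on a reduced fibre $C$, because only finitely many fibres are non-reduced. Let $\Sigma \in \vert h \vert$ be general through $P$. It is smooth, and $R = E \cap \Sigma$ is irreducible. The Zariski decomposition of $H - t\Sigma$ is $(1 - \frac{t}{2}) H + \frac{t}{2} E$. So $S(\Sigma) = 1/2$ and, by \eqref{eq:barycentre},
\[
S_\Sigma(w) = \tfrac34 S(H \vert_\Sigma; w) \leq \tau(\tfrac12 H \vert_\Sigma; w)
\]
whenever the centre of $w$ contains $P$. It is therefore enough to show that every effective $D \sim_\QQ \frac12 H \vert_\Sigma = C + \frac12 R$ is log canonical at $P$.

The divisor $C + \frac12 R$ is log canonical at $P$, so by convexity we may assume that $D$ omits one of its components. Let $C_1$ be a component of $C$ through $P$, with coefficient $a$ in $D$. If the omitted curve is not $C_1$, then it meets $C_1$ and has degree $1/2$ with respect to $D$. So $a \leq 1/2$ in any case. The number $(D - aC_1) \cdot C_1$ is $1$ if $C$ is smooth and $\frac12 + a \leq 1$ otherwise. We conclude by inversion of adjunction.
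\end{proof}

\begin{lemma} \label{lemma:fibrations}
Each of Nos.~6--10 has a K-semistable member.
\end{lemma}

\begin{proof}
We choose the following members. In Nos.~8 and~10, $y_0, y_1$ are coordinates on the conic.
\[
\begin{array}{ll}
\text{No.~6:} & x_1 x_3^2 + x_2 x_4^2 + (t_0^4 + t_1^4)(x_1^3 + x_2^3) = 0, \\
\text{No.~7:} & x_4 (x_1 x_3 - x_2^2) + x_2 x_3^2 + (t_0^5 + t_1^5) x_1^3 = 0, \\
\text{No.~8:} & \Gamma = \{ t_0 y_0^6 + t_1 y_1^6 = 0 \}, \\
\text{No.~9:} & x_1 x_3 x_4 + x_2^2 (x_3 + x_4) + (t_0^4 + t_1^4) x_1^3 = 0, \\
\text{No.~10:} & \Gamma = \{ t_0^2 y_0^5 + t_1^2 y_1^5 = 0 \}.
\end{array}
\]
In No.~6 let $Y = V$; its singularities are nodes outside $E = \{ x_1 = x_2 = 0 \}$. In No.~9 let $Y$ be the blow-up of the two singular lines, with exceptional divisor $E = E_1 \sqcup E_2$; it is smooth. In the other cases let $Y$ be as in Setup~\ref{set:blowups}. In No.~7 the curve $\Gamma \subset E \simeq \FF_1$ is the disjoint union of the negative section $\sigma$ and of a smooth plane quintic. In Nos.~7 and~9 let $\Pi$ be the strict transform of $\{ x_1 = x_2 = 0 \}$.

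In each case the involution $t_0 \leftrightarrow t_1$ and a non-trivial rescaling of $t_0/t_1$ lift to $Y$. In No.~9 we also use the involution $x_3 \leftrightarrow x_4$. The group so generated fixes no point of $\PP^1$. Thus the centre $Z \subset Y$ of an invariant prime divisor dominates $\PP^1$. In No.~9 moreover $Z \not\subseteq E$, since $E_1$ and $E_2$ are exchanged.

\emph{The case $Z \subseteq E$.} No.~6 is treated exactly as in Lemma~\ref{lemma:5}. In Nos.~7, 8 and~10 we have $W = \FF(3,2,1)$ or $\FF(2,2,2)$, and $E \in \vert 2M - 4L \vert$ on $W$. For $t \leq 1$ the divisor $H - tE$ is nef, and has degree at most $2$ on the conics $L \vert_E$. For $1 \leq t \leq 3/2$ its positive part is $(3-2t)M + 4(t-1)L$, which has degree $6 - 4t$ on these conics. Its negative part restricts to $(t-1)\Gamma$. Integrating gives $S(E) = 13/14$ in No.~7, and $S(E) = 7/8$ in Nos.~8 and~10.

If $Z$ is a nef curve on $E$, then \eqref{eq:horizontal} gives $S(V_t;Z) \leq 1$ for $t \leq 1$, and $S(V_t;Z) \leq (3-2t) + (t-1) \leq 1$ for $t \geq 1$. The remaining curve is $\sigma$ in No.~7. There we substitute $z = 6 - 4t$ for $t \geq 1$, and we find
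\[
S_E(\sigma) = \frac{1}{14} \left( \int_0^1 28 t^3\,dt + \frac32 \int_0^2 \Bigl( \frac{z^3}{12} + \frac{z^2}{2} + z \Bigr) dz \right) = \frac{25}{28}.
\]
So (AZ) applies with $\Sigma = E$.

From now on $Z \not\subseteq E$. Let $F$ be a general fibre of $Y \to \PP^1$, and let $P \in Z \cap F$ be a general closed point of a component. The series $V_t$ for $\Sigma = F$ form a decreasing family of subseries of $-K_F$. Let $w$ be a prime divisor over $F$ whose centre contains $P$. We claim that
\begin{equation} \label{eq:alpha}
\tau(-K_F;w) \leq \tfrac32 A(w),
\end{equation}
unless we are in No.~9 and $Z \subseteq \Pi$. On a smooth quartic del Pezzo surface, as in No.~10, this is \cite[Theorem~1.7]{cheltsov}. In the other cases one reduces to such a surface by contracting a $(-1)$-curve which avoids $P$. In No.~6, $F$ is a smooth cubic. In Nos.~7 and~8, $F$ is the blow-up of six points of a smooth conic, and one contracts one of the six exceptional curves. In No.~9 one contracts $\Pi \cap F$, which meets both $(-2)$-curves of $F$.

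\emph{Nos.~6, 8, 10.} Here $H - 2F - E$ is free and $H - 2F$ is not big. So the base locus of $V_t$ lies in $E$, and $n(V_t;w) = 0$. We conclude by \eqref{eq:barycentre}, \eqref{eq:alpha} and (AZ).

\emph{Nos.~7 and 9, with $Z \not\subseteq \Pi$.} In degree $k$, the series $V_t$ is spanned by the monomials $x^\alpha$ with $\sum \alpha_i d_i \geq kt$; here $0 \leq t \leq 3$. If $t \leq 2$ or $x_1(P) \neq 0$, then $n(V_t;w) = 0$ and $S(V_t;w) \leq A(w)$ as before. Otherwise $x_2(P) \neq 0$ and the curve $\{ x_1 = 0 \} \subset F$ is smooth at $P$, so $w(x_1) \leq A(w)$. All monomials of $V_t$ are divisible by $x_1^{(t-2)k}$, and $x_1^{(t-2)k} x_2^{(3-t)k}$ is one of them. By \eqref{eq:barycentre} and \eqref{eq:alpha},
\[
S(V_t;w) \leq (t-2) w(x_1) + (3-t) A(w) \leq A(w).
\]

\emph{No.~7, with $Z \subseteq \Pi$.} The curve $\lambda = \Pi \cap F$ is one of the six exceptional curves. Near $P$ it is defined by $x_1$, and $x_3(P) \neq 0$. The monomials in $x_1, x_3$ show that $n(V_t;w) \leq \frac12 \max\{t-1,0\} \, w(\lambda)$. As $\vol(V_t)$ is non-increasing on $[0,3]$, the average of this bound is at most $\frac13 w(\lambda)$. So
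\[
S_F(w) \leq \tfrac23 \tau(-K_F;w) + \tfrac19 w(\lambda).
\]
We must show that $\frac23 D + \frac19 \lambda$ is log canonical at $P$ for every effective $D \sim_\QQ -K_F$. The curve $\lambda$ meets the $(-2)$-curve $E \cap F$ and five $(-1)$-curves, and these six curves are pairwise disjoint. Let $s$ be the coefficient of $\lambda$ in $D$. Intersecting $D$ with the six curves, we see that the first has coefficient at least $s/2$ and the others at least $s-1$. From $(D - s\lambda) \cdot \lambda = 1 + s$ we get $s/2 + 5(s-1) \leq 1 + s$, that is $s \leq 4/3$. We also get
\[
((D - s\lambda) \cdot \lambda)_P \leq 1 + \tfrac{s}{2} - 4 \max\{s-1,0\} \leq \tfrac32.
\]
Since $\frac23 s + \frac19 \leq 1$, inversion of adjunction along $\lambda$ gives what we need.

\emph{No.~9, with $Z \subseteq \Pi$.} We use (AZ) with $\Sigma = \Pi \simeq \FF_0$. Let $\Pi' = \{ x_1 = x_3 + x_4 = 0 \}$, so that $H \sim 3F + 2\Pi + E + \Pi'$. For $0 \leq t \leq 2$ the negative part of $H - t\Pi$ is $\frac{t}{2} E + \max\{t-1,0\} \, \Pi'$. Indeed, these multiplicities are forced by the rulings of $E$ and $\Pi'$. The remainder is nef, because it is $3F$ for $t = 2$, and for $t = 1$ its double is generated by the multiples of $x_1^2$, $x_2^2$, $x_1 x_3$, $x_1 x_4$. On $\Pi$ the positive part has degree $\min\{1, 2-t\}$ on $F \cap \Pi$, and degree $1+t$ on the other ruling. Hence
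\[
S(\Pi) = \frac{6}{16} \int_0^2 t (1+t) \min\{1,2-t\}\,dt = \frac{29}{32}.
\]
If $Z$ is a curve, \eqref{eq:horizontal} gives $S(V_t;Z) \leq \frac12 \min\{1,2-t\} + \max\{t-1,0\} \leq 1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
Nos.~1, 2, 3, 4 are the families $H_{10}$, $H_{11}$, $H_8$, $H_{12}$, which have K-polystable members by \cite[Main Theorem]{hyperelliptic}. The others are covered by Lemmas~\ref{lemma:Q}--\ref{lemma:fibrations}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a component of $\cM$ with a K-semistable member and no smooth member. Its generic member is K-semistable and singular. By Propositions~\ref{prop:scrolls} and~\ref{prop:quadrics}, the component is the closure of a family in Table~\ref{table}.

Conversely, let $X$ be a general member of one of these families. It is K-semistable by Proposition~\ref{prop:existence}, and its small deformations are locally trivial by Lemma~\ref{lemma:local}(i). So a component through $X$ is the closure of a family in the table with the same degree and the same singularities as $X$. Moreover the crepant resolutions, with their exceptional divisors, are deformation equivalent. It remains to see that these data separate the sixteen families. The degree and the singularities do so, except within the following three groups.

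For Nos.~3, 5, 6 the resolution is a conic bundle over $\FF_0$, $\PP^2$, $\FF_0$, with discriminant of degree $(6,2)$, $7$, $(5,4)$. Its Euler number is $0$, $-22$, $-14$ respectively. For Nos.~8 and~10 the Hodge number $h^{1,2}$ of the resolution is the genus of $\Gamma$, which is $0$ and $4$. For Nos.~14, 15, 16 this genus is $3$, $4$, $3$, and the exceptional divisors are $\FF_0$ in No.~14 and $\FF_1$ in No.~16.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The Gorenstein locus is open in the K-moduli stack, and it coincides with the K-semistable locus of $\cM$. Exactly $79$ of the $105$ smooth families have a K-semistable general member \cite{book}: the $78$ families with a K-polystable general member, and family 2.26. Theorem~\ref{thm:main} adds sixteen components, whose degrees are listed in Table~\ref{table}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{hyperelliptic}
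H.~Abban, I.~Cheltsov, A.~Dubouloz, K.~Fujita, T.~Kishimoto, and J.~Park, \emph{On K-stability of singular hyperelliptic Fano 3-folds}, arXiv:2602.12474.

\bibitem{az}
H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

\bibitem{altmann}
K.~Altmann, \emph{The versal deformation of an isolated toric Gorenstein singularity}, Invent. Math. \textbf{128} (1997), 443--479.

\bibitem{book}
C.~Araujo, A.-M.~Castravet, I.~Cheltsov, K.~Fujita, A.-S.~Kaloghiros, J.~Martinez-Garcia, C.~Shramov, H.~S\"u\ss, and N.~Viswanathan, \emph{The Calabi problem for Fano threefolds}, London Math. Soc. Lecture Note Ser., vol.~485, Cambridge University Press, 2023.

\bibitem{beauville}
A.~Beauville, \emph{Fano threefolds and K3 surfaces}, The Fano Conference, Univ. Torino, 2004, pp.~175--184.

\bibitem{blx}
H.~Blum, Y.~Liu, and C.~Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. \textbf{171} (2022), 2753--2797.

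\bibitem{dcm}
M.~A.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 759--772.

\bibitem{cheltsov}
I.~Cheltsov, \emph{Log canonical thresholds of del Pezzo surfaces}, Geom. Funct. Anal. \textbf{18} (2008), 1118--1144.

\bibitem{casagrande_druel}
I.~Cheltsov, T.~Duarte Guerreiro, K.~Fujita, I.~Krylov, and J.~Martinez-Garcia, \emph{K-stability of Casagrande--Druel varieties}, J. Reine Angew. Math. \textbf{818} (2025).

\bibitem{cps}
I.~Cheltsov, V.~Przyjalkowski, and C.~Shramov, \emph{Hyperelliptic and trigonal Fano threefolds}, Izv. Math. \textbf{69} (2005), 365--421.

\bibitem{fujita}
K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\QQ$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019), 309--338.

\bibitem{takao_fujita}
T.~Fujita, \emph{Classification theories of polarized varieties}, London Math. Soc. Lecture Note Ser., vol.~155, Cambridge University Press, 1990.

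\bibitem{gross}
M.~Gross, \emph{Deforming Calabi--Yau threefolds}, Math. Ann. \textbf{308} (1997), 187--220.

\bibitem{gnpp}
F.~Guill\'en, V.~Navarro Aznar, P.~Pascual Gainza, and F.~Puerta, \emph{Hyperr\'esolutions cubiques et descente cohomologique}, Lecture Notes in Math., vol.~1335, Springer, 1988.

\bibitem{jpr}
P.~Jahnke, T.~Peternell, and I.~Radloff, \emph{Threefolds with big and nef anticanonical bundles I}, Math. Ann. \textbf{333} (2005), 569--631.

\bibitem{jr}
P.~Jahnke and I.~Radloff, \emph{Gorenstein Fano threefolds with base points in the anticanonical system}, Compos. Math. \textbf{142} (2006), 422--432.

\bibitem{klpz}
A.-S.~Kaloghiros, Y.~Liu, A.~Petracci, and J.~Zhao, \emph{The boundary of K-moduli of prime Fano threefolds of genus twelve}, arXiv:2603.29827.

\bibitem{li}
C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017), 3147--3218.

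\bibitem{liu}
Y.~Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. \textbf{154} (2018), 1131--1158.

\bibitem{mallory}
D.~Mallory, \emph{On the K-stability of blow-ups of projective bundles}, arXiv:2412.11028.

\bibitem{minagawa}
T.~Minagawa, \emph{Deformations of weak Fano 3-folds with only terminal singularities}, Osaka J. Math. \textbf{38} (2001), 533--540.

\bibitem{namikawa}
Y.~Namikawa, \emph{Smoothing Fano 3-folds}, J. Algebraic Geom. \textbf{6} (1997), 307--324.

\bibitem{petracci}
A.~Petracci, \emph{Some examples of non-smoothable Gorenstein Fano toric threefolds}, Math. Z. \textbf{295} (2020), 751--760; arXiv:1804.07960.

\bibitem{prokhorov_degree}
Yu.~Prokhorov, \emph{The degree of Fano threefolds with canonical Gorenstein singularities}, Mat. Sb. \textbf{196} (2005), 81--122.

\bibitem{prokhorov_rationality}
Yu.~Prokhorov, \emph{Rationality of Fano threefolds with terminal Gorenstein singularities, I}, arXiv:1907.05678.

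\bibitem{reid}
M.~Reid, \emph{Canonical 3-folds}, Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980, pp.~273--310.

\bibitem{zhuang_product}
Z.~Zhuang, \emph{Product theorem for K-stability}, Adv. Math. \textbf{371} (2020), 107250.

\bibitem{zhuang}
Z.~Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. \textbf{226} (2021), 195--223.

\end{thebibliography}

\end{document}
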